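\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frC}{\mathfrak{C}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\Sh}{\mathfrak{Sh}}
\newcommand{\sh}{\mathit{sh}}
\newcommand{\mush}{\mu\mathit{sh}}
\newcommand{\ms}{\mathit{ss}}
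\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator*{\colim}{colim}

\title{Sheaf quantization in Liouville manifolds which are not Weinstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the category of microsheaves on the core of a Liouville domain is a deformation invariant and receives objects from exact Lagrangians, with no hypothesis on the core. For torus bundle domains this category is not compactly generated. We deduce that in each even dimension at least six, there is a Liouville domain which meets the topological conditions to be Weinstein but embeds in no Weinstein manifold of that dimension. In dimension at least eight, it can be taken to be a ball.
\end{abstract}

\maketitle

{\scriptsize \tableofcontents}

\section{Introduction}

A Liouville domain is a compact exact symplectic manifold $(W,\lambda)$ whose Liouville vector field $Z$ points outward along the boundary. The points which the flow never carries to the boundary form the core $\frc$. When $Z$ is gradient-like, the domain is called Weinstein. The core is then a union of isotropic cells, and the wrapped Fukaya category can be computed from it by sheaf theory \cite{NS,GPS}.

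In general the core can have chaotic dynamics and more than half the dimension of $W$. The classical examples, due to McDuff, Geiges and Mitsumatsu \cite{McD,Ge1,Mit}, fail to be Weinstein for a topological reason: they have homology above the middle degree. Whether there is any obstruction other than topology is a standing question \cite{Laz,BC}. Products with $\CC$ tend to be Weinstein \cite{EOY,BC}, and candidates for a counterexample continue to be proposed \cite{Hoz}.

In this article we extend sheaf quantization to all Liouville domains, and use it to find such an obstruction.

\vspace{2mm}

Let us recall the category in question. Following \cite{She}, Nadler and Shende \cite{NS} construct a sheaf of categories $\mush$ on any contact manifold equipped with a topological structure called Maslov data. We apply this to the contactization $W\times\R$. For a closed set $\Lambda\subset\partial W$, let $\frc_\Lambda$ be the union of the core and the trajectories ending on $\Lambda$, and put
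$$\Sh_\Lambda(W,\lambda)=\Gamma(W\times 0,\ \mush_{\frc_\Lambda\times 0}).$$
Supports of microsheaves on $W\times0$ are $Z$-invariant \cite[Prop.~6.5.2, Thm.~6.5.4]{KS}. So this is also the category of all such microsheaves whose support meets $\partial W$ inside $\Lambda$.

The main theorem of \cite{NS} says that $\Sh_\emptyset$ receives objects from compact exact Lagrangians and is invariant under homotopy, provided the cores involved are `sufficiently isotropic'. Li removed this hypothesis from the homotopy, while keeping it at the two ends (see \cite[\S1]{NS}). The theory has since been extended to Lagrangian correspondences, still for isotropic cores \cite{LNS}. The problem of dropping isotropicity is posed in \cite[\S8]{NS}. Our first result solves it.

\begin{theorem}\label{thm:main}
Let $(W,\lambda)$ be any Liouville domain equipped with Maslov data, and let $\Lambda\subset\partial W$ be any closed set.
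\begin{enumerate}
\item {\bf Presentability.} The category $\Sh_\Lambda(W,\lambda)$ is presentable.
\item {\bf Invariance.} If $(W,\lambda+df)$ is also a Liouville domain and $f$ vanishes near $\Lambda$, then
$\Sh_\Lambda(W,\lambda)\simeq\Sh_\Lambda(W,\lambda+df)$.
\item {\bf Subdomains.} An exact codimension zero embedding of a Liouville domain $W'$ into the interior of $W$ gives a fully faithful functor $\Sh_\emptyset(W')\hookrightarrow\Sh_\Lambda(W)$ which preserves limits and colimits.
\item {\bf Lagrangian objects.} A closed exact Lagrangian $L$ in the interior of $W$, with secondary Maslov data, gives a fully faithful functor $Loc(L)\hookrightarrow\Sh_\emptyset(W)$.
\end{enumerate}
\end{theorem}

Here an embedding is exact if it preserves the Liouville forms up to an exact form. Secondary Maslov data is a homotopy between the ambient Maslov data and the fiber polarization of $T^*L$. A Liouville homotopy changes $\lambda$, up to a diffeomorphism of the completion, by the differential of a compactly supported function \cite[Prop.~11.8]{CE}. Thus $\Sh_\emptyset$ is invariant under all Liouville homotopies.

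\vspace{2mm}

One would next like to extend the comparison of \cite{GPS}, and identify $\Sh_\emptyset(W)$ with modules over the wrapped Fukaya category for every $W$. This is impossible, because module categories are compactly generated. Let $W_A$ be the four-dimensional torus bundle domain of \cite{Ge1,Mit} attached to a matrix $A\in SL_2(\Z)$ of trace greater than two.

\begin{theorem}\label{thm:notcg}
For every $m\ge0$ and any Maslov data, the category $\Sh_\emptyset(W_A\times D^*T^m)$ with coefficients in $\FF_2$ is not compactly generated.
\end{theorem}

The closest earlier result is due to Cieliebak, Lazarev, Massoni and Moreno \cite{CLMM}. They show that the Lagrangian cylinders over closed orbits in $W_A$ fail Abouzaid's generation criterion, and are not split-generated by finitely many of them.

By Theorem \ref{thm:main}(3), the failure of compact generation passes from a subdomain to any domain containing it. The larger domain can have much less topology, and we obtain:

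\begin{theorem}\label{thm:nonweinstein}
For every $n\ge3$ there is a simply connected Liouville domain of dimension $2n$ which has a smooth handle decomposition with all indices at most $n$, but which admits no symplectic embedding into any Weinstein manifold of dimension $2n$. For $n\ge4$ it can be chosen diffeomorphic to the ball.
\end{theorem}

In particular, for $n\geq 4$ there is a finite type Liouville structure on $\R^{2n}$ which is neither homotopic nor symplectomorphic to a Weinstein structure. By Eliashberg's existence theorem \cite[Thm.~13.1]{CE}, each domain in Theorem \ref{thm:nonweinstein} does carry a Weinstein structure in the same homotopy class of nondegenerate two-forms.

\begin{remark}
We do not know whether the first assertion of Theorem \ref{thm:nonweinstein} holds for $n=2$, or the second for $n=3$. We also do not compare the functors of Theorem \ref{thm:main} with those of \cite{NS} when both are defined.
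\end{remark}

Isotropicity enters \cite{NS} in two places: in representing microsheaves by sheaves, and in the full faithfulness of nearby cycles. For the first, we use the doubling idea of Viterbo and Guillermou \cite{Vit,Gui}, developed in \cite{NS,KL}. We observe that the relevant compact set can be made to project injectively to the base, after which gluing microsheaves reduces to gluing sheaves (Theorem \ref{thm:anti}). For the second, we replace nearby cycles by a left adjoint, computed by a positive flow as in Kuo's wrapping formula \cite{Kuo}. It is an equivalence because it can be interleaved with the translation functors of Tamarkin \cite{Tam} (Proposition \ref{prop:interleave}). These arguments take place in a cosphere bundle, and \S\ref{sec:descent} reduces the general case to that one. Theorem \ref{thm:notcg} comes from Nakayama's lemma over a noncommutative valuation ring (\S\ref{sec:notcg}). The examples are built in \S\ref{sec:examples}.

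\vspace{2mm}
{\bf Sheaf conventions.}
Categories are $\infty$-categories, and presheaves of categories are sheafified among all categories, as in \cite[\S6]{NS}. Coefficients lie in a compactly generated rigid stable symmetric monoidal category $\cC$, for instance modules over any $E_\infty$-ring. Rigidity, which \cite{NS} does not ask for, is needed only to quote \cite{Kuo,Zh}. We write $\sh(M)$ for sheaves on a manifold $M$, possibly twisted by a map $M\to BPic(\cC)$. Locally on $M$ these are ordinary sheaves. We write $\ms(F)\subset S^*M$ for the microsupport with the zero section removed.

\section{Microlocal quotients and contact flows}\label{sec:flows}

The flows we need are not compactly supported, and are defined only on an open subset of a cosphere bundle. Here we explain how they act on the corresponding quotient of $\sh(M)$.

\subsection{Quotients}
Let $\Omega\subset S^*M$ be open. A sheaf is \emph{null on $\Omega$} if its microsupport misses $\Omega$. A morphism is an \emph{isomorphism on $\Omega$} if its cone is null there. Let $\cT(\Omega)$ be the quotient of $\sh(M)$ by the sheaves null on $\Omega$. By definition, $\mush$ is the sheafification of $\cT$.

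Null sheaves are closed under limits and colimits \cite[\S\S3--4]{Zh}. Hence $\cT(\Omega)$ is presentable, and each restriction $\cT(\Omega)\to\cT(\Omega')$ has fully faithful left and right adjoints. For $X$ closed in $\Omega$ or in a larger open set, let $\cT_X(\Omega)$ be the subcategory of objects with microsupport in $X$. It is the kernel of restriction to $\Omega\setminus X$, so it is presentable and closed under limits and colimits. In particular, for a sequential colimit,
\begin{equation}\label{eq:colim}
\ms(\colim F_n)\subset\bigcap_N\overline{\bigcup_{n\ge N}\ms(F_n)}.
\end{equation}
For an increasing sequence of open sets,
\begin{equation}\label{eq:exhaust}
\cT_X\Big(\bigcup\Omega_n\Big)=\lim\cT_X(\Omega_n).
\end{equation}
Indeed, without the support condition the comparison functor is conservative. It also has a fully faithful left adjoint, which takes a compatible system to the colimit of its images under the left adjoints of restriction. The support condition can then be checked on each $\Omega_n$.

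\subsection{Families}
Fix a contact form $\alpha$ on $\Omega$ and an open interval $I$. Then $\Omega\times T^*I$, with the form $\alpha+\sigma\,ds$, is an open subset of $S^*(M\times I)$. Let $p:M\times I\to M$ be the projection. For $F\in\sh(M\times I)$ and a compact interval $J\subset I$, put $F_J=p_*(F|_{M\times J})$. When $J=\{s\}$ we call this the slice $F_s$.

\begin{lemma}\label{lem:families}
\begin{enumerate}
\item $F$ is null on $\Omega\times T^*I$ if and only if every $F_J$ is null on $\Omega$. In particular $F\mapsto F_J$ defines a functor $\cT(\Omega\times T^*I)\to\cT(\Omega)$.
\item If $F\in\cT(\Omega\times T^*I)$ is supported in $\{\sigma\le0\}$, then $F_{[a,b]}\to F_a$ is an isomorphism. If it is supported in $\{\sigma\ge0\}$, then $F_{[a,b]}\to F_b$ is an isomorphism.
\item Each slice gives an equivalence $\cT_{\{\sigma=0\}}(\Omega\times T^*I)\to\cT(\Omega)$, with inverse $p^*$.
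\end{enumerate}
\end{lemma}

\begin{proof}
The first two assertions are local on $M$, so we may assume there is no twist. For conic open $U\subset T^*M$, write $\sh(M;U)$ for the quotient by sheaves with microsupport disjoint from $U$. Zhang's K\"unneth formula \cite{Zh} states that the external product induces an equivalence
$$\sh(M;U)\otimes\sh(I;U')\simeq\sh(M\times I;U\times U').$$
Take $U$ to be the cone over $\Omega$. With $U'=T^*I$, the formula identifies $\cT(\Omega\times T^*I)$ with $\cT(\Omega)$-valued sheaves on $I$, which gives (1). The functor $\Gamma_c((a,b],-)$ preserves colimits and kills sheaves on $I$ microsupported in $\{\sigma\le0\}$. So it factors through $\sh(I;\{\sigma>0\})$, and the formula with $U'=\{\sigma>0\}$ gives the first half of (2). The second half is symmetric.

For (3), let $F$ be a sheaf whose microsupport over $\Omega$ lies in $\{\sigma=0\}$. By (2), all restriction maps among the $F_J$ are isomorphisms on $\Omega$. So the same holds for the map from $p_*F=\lim F_J$ to each $F_J$. By (1), $p^*p_*F\to F$ is an isomorphism on $\Omega\times T^*I$. Since also $(p^*G)_s=G$, the claim follows.
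\end{proof}

If $F$ is supported in $\{\sigma\le0\}$, the diagram $F_a\xleftarrow{\sim}F_{[a,b]}\to F_b$ defines a \emph{continuation map} $F_a\to F_b$. As $F_b=\colim_{a\uparrow b}F_{[a,b]}$, we have
\begin{equation}\label{eq:cont}
F_b=\colim_{a\uparrow b}F_a.
\end{equation}

\subsection{Flows}
Let $V\subset S^*M$ be open, with a contact form. Let $h:V\to\R$ be a contact Hamiltonian whose flow $\phi^s$ is complete. For an open interval $I\ni0$, an \emph{$h$-family} is an object of $\cT(V\times T^*I)$ supported in $\{\sigma=-h\}$.

\begin{proposition}\label{prop:flow}
Each slice is an equivalence from $h$-families to $\cT(V)$. The family with $F_0=F$ is supported on
$$\{(\phi^sv,\ s,\ -h(\phi^sv)):v\in\ms(F),\ s\in I\}.$$
The autoequivalence $\Phi^s:F_0\mapsto F_s$ moves microsupports by $\phi^s$.
\end{proposition}

\begin{proof}
We first recall the case of compactly supported $h$ and bounded $I$. The kernel of Guillermou, Kashiwara and Schapira \cite[\S3]{GKS} (see \cite{Kuo} for our coefficients), applied fiberwise over $I$, gives an autoequivalence of $\sh(M\times I)$. It is the identity on the slice at $0$, and on the slice at $s$ it is an autoequivalence moving microsupports by $\phi^s$. On $S^*M\times T^*I$ it moves microsupports by a contactomorphism which covers $(v,s)\mapsto(\phi^sv,s)$ and takes $\{\sigma=0\}$ to $\{\sigma=-h\}$.

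The kernel also acts on twisted sheaves. For small times it is supported near the diagonal, where the two pullbacks of the twist agree. In general one composes many copies of the kernel for time $s/N$.

Now exhaust $V$ and $I$ by relatively compact open subsets $\Omega_n$ and intervals $I_n$, and put
$$\widetilde\Omega_n=\{(v,s,\sigma):s\in I_n,\ \phi^{-s}v\in\Omega_n\}.$$
By Lemma \ref{lem:families}(1), applied locally, the slice at $s\in I_n$ is a functor
$\cT_{\{\sigma=-h\}}(\widetilde\Omega_n)\to\cT(\phi^s\Omega_n)$.
To study it we may cut off $h$ outside a compact set. The autoequivalence above then identifies it with the functor of Lemma \ref{lem:families}(3), so it is an equivalence and has the stated effect on supports. Pass to the limit using \eqref{eq:exhaust}.
\end{proof}

When $h\ge0$, continuation gives natural transformations $c:\mathrm{id}\to\Phi^s$ for $s\ge0$. The next lemma is the easy half of the wrapping formula of \cite{Kuo}.

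\begin{lemma}\label{lem:wrap}
Suppose $h\ge0$ vanishes on a closed set $X\subset V$. Then the left adjoint of $\cT_X(V)\subset\cT(V)$ inverts $c_F:F\to\Phi^sF$ for every $F\in\cT(V)$.
\end{lemma}

\begin{proof}
The flow fixes $X$ pointwise. So for $G\in\cT_X(V)$ the family through $G$ lies in $\{\sigma=0\}$, and $c_G$ is an isomorphism. By naturality, the composite
$$\Hom(F,G)\xrightarrow{\Phi^s}\Hom(\Phi^sF,\Phi^sG)\xrightarrow{c_F^*}\Hom(F,\Phi^sG)$$
is composition with $c_G$. Hence $c_F^*$ is an isomorphism. As $\Phi^sG\simeq G$, we are done.
\end{proof}

Call $\Omega\subset V$ \emph{forward invariant} if $\phi^s\Omega\subset\Omega$ for all $s\ge0$.

\begin{lemma}\label{lem:shrink}
Suppose $h$ vanishes on a closed $\phi$-invariant set $X$. Let $\Omega\subset V$ be a forward invariant open set which meets every trajectory. Then the restriction $\cT_X(V)\to\cT_X(\Omega)$ is an equivalence.
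\end{lemma}

\begin{proof}
The sets $\phi^{-n}\Omega$ exhaust $V$. By \eqref{eq:exhaust}, it suffices to show that restriction $\cT_X(\Omega')\to\cT_X(\phi^1\Omega')$ is an equivalence for each forward invariant open $\Omega'$. The functor $\Phi^1$ induces an equivalence between these categories, and we claim it is isomorphic to restriction.

Let $F\in\cT(V)$ have $\ms(F)\cap\Omega'\subset X$. Its family lies in $\{\sigma=0\}$ over the open set of $(v,s)$ with $\phi^{-s}v\in\Omega'$. This set contains $\phi^1\Omega'\times[0,1]$. Apply Lemma \ref{lem:families}(2) near each point of $\phi^1\Omega'$. We find that the natural maps $F_0\leftarrow F_{[0,1]}\to F_1$ are isomorphisms on $\phi^1\Omega'$.
\end{proof}

\section{Antimicrolocalization along a hypersurface}\label{sec:anti}

In general, a section of $\mush$ over a compact set need not come from a single sheaf. We show that it does if the set lies in a hypersurface transverse to a Reeb flow and projects injectively to the base. No regularity of the supports is assumed. Write $\pi:S^*M\to M$ for the projection.

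\begin{theorem}\label{thm:anti}
Let $V\subset S^*M$ be open, with a contact form. Let $u:V\to\R$ have derivative $1$ along the Reeb field. Let $X\subset\{u=0\}$ be closed in $V$, and let $K\subset\{u=0\}$ be a compact set on which $\pi$ is injective. Then the natural functor
$$\colim_{\Omega\supset K}\cT_X(\Omega)\longrightarrow\mush_X(K)$$
is an equivalence.
\end{theorem}

\begin{proof}
For compact $K'\subset K$, put $\cP(K')=\colim_{\Omega\supset K'}\cT_X(\Omega)$. The functor $\cP(K')\to\mush_X(K')$ is an equivalence when $K'$ is a point. Since $K$ has finite covering dimension, it is enough to show that $\cP$ defines a sheaf on $K$. By \cite[Thm.~7.3.4.9]{HTT} there are three conditions to check. Two are clear: $\cP(\emptyset)=0$, and $\cP(K')$ is the colimit of the values on compact neighborhoods of $K'$. The third is that
\begin{equation}\label{eq:MV}
\cP(K_1\cup K_2)\to\cP(K_1)\times_{\cP(K_1\cap K_2)}\cP(K_2)
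\end{equation}
is an equivalence. Given open sets $\Omega_i\supset K_i$, write $\Omega_{12}=\Omega_1\cap\Omega_2$. Then \eqref{eq:MV} is the filtered colimit of the functors
$$m:\cT_X(\Omega_1\cup\Omega_2)\to\cT_X(\Omega_1)\times_{\cT_X(\Omega_{12})}\cT_X(\Omega_2).$$
Fix $\Omega_1,\Omega_2$. We will find smaller neighborhoods $\Omega_i'\supset K_i$ and a functor
$$d:\cT_X(\Omega_1)\times_{\cT_X(\Omega_{12})}\cT_X(\Omega_2)\to\cT_X(\Omega'_1\cup\Omega'_2)$$
such that $dm$ and $md$ are both isomorphic to restriction. It follows that the exact functor \eqref{eq:MV} is an equivalence on homotopy categories, hence an equivalence.

Since $\pi|_K$ is injective, the compact sets $\pi(K_i)$ and $\pi(K\setminus\Omega_i)$ are disjoint. So there are open sets $U_i\supset\pi(K_i)$ in $M$ with $K\cap\pi^{-1}(\overline U_i)\subset\Omega_i$. Choose $h\ge0$, equal to $1$ near $K$, whose compact support $S\subset V$ is so close to $K$ that $S\cap\pi^{-1}(\overline U_i)\subset\Omega_i$. Let $\phi$ be its flow. Choose $s>0$ so small that
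\begin{equation}\label{eq:small}
\phi^{-s}(K)\cap X=\emptyset,\qquad
\phi^{r}\big(S\cap\pi^{-1}(\overline U_i)\big)\subset\Omega_i\quad\text{for }|r|\le2s.
\end{equation}
The first condition can be met because $\phi$ is the Reeb flow near $K$. Put $U_{12}=U_1\cap U_2$, and for $i\in\{1,2,12\}$ put
$$\Omega_i'=\Omega_i\cap\pi^{-1}(U_i)\cap\phi^s(\Omega_i\setminus X).$$
Then $\Omega'_{12}=\Omega_1'\cap\Omega_2'$, and $\Omega_i'\supset K_i$ for $i=1,2$.

As $h$ has compact support, \cite{GKS} gives for each $F\in\sh(M)$ an actual sheaf $\widetilde F$ on $M\times(-2s,2s)$ with $\widetilde F_0=F$. Its nonzero microsupport is as in Proposition \ref{prop:flow}, and contains no covector of the form $\sigma\,ds$. Let $DF$ be the fiber of the continuation map $F\to\widetilde F_s$. This functor has two properties, for each $i\in\{1,2,12\}$.

\vspace{1mm}
(a) \emph{If $F$ is null on $\Omega_i$, then $DF|_{U_i}=0$.} A point of $\ms(\widetilde F)$ over $U_i$ with $\sigma\neq0$ would give $v\in S\cap\pi^{-1}(U_i)$ and $|r|<2s$ with $\phi^{-r}v\in\ms(F)$. This contradicts \eqref{eq:small}. So over $U_i$ the sheaf $\widetilde F$ is constant in the time direction \cite[Prop.~5.4.5]{KS}, and its continuation map is an isomorphism there.

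\vspace{1mm}
(b) \emph{If $\ms(F)\cap\Omega_i\subset X$, then $DF\to F$ is an isomorphism on $\Omega_i'$.} Indeed, $\widetilde F_s$ is null on $\phi^s(\Omega_i\setminus X)$.

\vspace{1mm}
By (a) and the universal property of quotients, $D$ descends to compatible functors $\cT(\Omega_i)\to\sh(U_i)$. Sheaves glue on the base, so we may define $d$ as the composite
$$\cT_X(\Omega_1)\times_{\cT_X(\Omega_{12})}\cT_X(\Omega_2)\to\sh(U_1)\times_{\sh(U_{12})}\sh(U_2)=\sh(U_1\cup U_2)\to\cT(\Omega_1'\cup\Omega_2').$$
The transformation $D\to\mathrm{id}$ likewise descends, compatibly in $i$, to a transformation of functors $\cT(\Omega_i)\to\cT(\Omega_i')$. By (b), it shows that $d$ lands in $\cT_X$, and it identifies $dm$ and $md$ with restriction.
\end{proof}

\section{Invariance in a cosphere bundle}\label{sec:model}

We now compare the cores of different Liouville forms, assuming that the whole contactization is an open subset of a cosphere bundle. We allow extra factors of $T^*\R$. These will serve both to parameterize a deformation and to stabilize.

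\subsection{Cores in families}
Let $\widehat W=W\cup([0,\infty)\times\partial W)$ be the completion, and put $Cone(\Lambda)=[0,\infty)\times\Lambda$. Let $B=\R^k$ with $k\ge0$, and consider
$$V=\widehat W\times T^*B\times\R,\qquad\alpha=dt+\lambda+\beta\,db.$$
For $U\subset B$ open, write $V_U$ for the part of $V$ over $U$.

\begin{definition}
A smooth function $f$ on $\widehat W\times B$ is \emph{admissible} if the following hold.
\begin{itemize}
\item The functions $f$ and $\partial_bf$ are bounded.
\item It equals one fixed constant near $Cone(\Lambda)\times B$ and wherever $w$ lies outside some compact subset of $\widehat W$.
\item For each $b$, the Liouville field $Z_b$ of $\lambda+df(\cdot,b)$ is outward transverse to all $\{r\}\times\partial W$ with $r\ge0$.
\end{itemize}
\end{definition}

Fix an admissible $f$ and put $u=t-f$. Then $\alpha=du+(\lambda+\beta\,db+df)$. The form in parentheses has the complete Liouville field
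$$Z_f=Z_b+(\beta+\partial_bf)\,\partial_\beta$$
on $\widehat W\times T^*B$, which preserves $b$. In the coordinates $(y,u)\in(\widehat W\times T^*B)\times\R$, a Hamiltonian $g(u)$ generates the contact vector field
\begin{equation}\label{eq:field}
g(u)\,\partial_u+g'(u)\,Z_f.
\end{equation}
This field is complete on each $V_U$ if $g'$ is bounded.

For $C>\sup|\partial_bf|$, the open set
$$O=\{|\beta|>C\}\cup\{w\notin W\cup Cone(\Lambda)\}\subset\widehat W\times T^*B$$
is forward invariant under $Z_f$. Let $\frC_f\subset\{u=0\}$ be the set of points whose $Z_f$-trajectory never meets $O$. It is closed, invariant, and independent of $C$. On $\frC_f$, the coordinate $\beta$ is determined by $(w,b)$, since two solutions of the equation for $\beta$ diverge exponentially. Where $f$ is independent of $b$, the set $\frC_f$ is the product of the zero section with the relative core of $\lambda+df$. For compact $I\subset B$, define the compact set
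$$K_I=\frC_f\cap\{w\in W,\ b\in I\}.$$

For the rest of this section, we suppose that $V$ is identified, as a cooriented contact manifold, with an open subset of some $S^*M$. Our goal is:

\begin{theorem}\label{thm:model}
Let $I\subset B$ be nonempty, compact and convex, and suppose $K_I$ projects injectively to $M$. Then microlocalization is an equivalence
$$\cT_{\frC_f}(V)\xrightarrow{\sim}\mush_{\frC_f}(K_I).$$
\end{theorem}

\subsection{Changing the primitive}
Fix an open set $U\subset B$. Put $\cA_f(U)=\cT_{\frC_f}(V_U)$, and let $L_f$ be the left adjoint to the inclusion of $\cT_{\{t\ge f\}}(V_U)$ in $\cT(V_U)$. For admissible functions, write $f'\ll f$ if $\inf(f-f')>0$.

\begin{lemma}\label{lem:lands}
If $f'\ll f$, then $L_f$ carries $\cA_{f'}(U)$ into $\cA_f(U)$. This functor commutes with restriction to smaller $U$.
\end{lemma}

\begin{proof}
Choose $g$ with bounded derivative, positive for $u<0$ and zero for $u\ge0$. Let $\phi$ be the flow of $g(u)$, and let $\Phi=\Phi^1$. For $F\in\cA_{f'}(U)$, take the colimit along continuation maps
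$$F_\infty=\colim\,(F\to\Phi F\to\Phi^2F\to\cdots).$$
By Lemma \ref{lem:wrap}, $L_f$ inverts $F\to F_\infty$. We claim that $F_\infty$ is supported in $\frC_f$. It then follows that $L_fF=F_\infty$, and this formula commutes with restriction.

By \eqref{eq:field}, for $u<0$ we have
$$\phi^n(y,u)=(Z_f^{-r_n}y,\ u_n),\qquad e^{-r_n}=g(u_n)/g(u),$$
where $Z_f^r$ denotes the flow of $Z_f$. On $\frC_{f'}$ the function $u=f'-f$ takes values in a compact subset of $(-\infty,0)$. So $u_n\to0$ and $r_n\to\infty$, uniformly on $\frC_{f'}$. By \eqref{eq:colim}, each point of $\ms(F_\infty)$ has the form $(y,0)$, where $y=\lim Z_f^{-r_j}y_j$, the points $y_j$ come from $\frC_{f'}$, and $r_j\to\infty$.

Take $C$ large enough that the same set $O$ serves for $f$ and $f'$. Suppose $Z_f^ry\in O$ for some $r$. Since $O$ is open and forward invariant under $Z_f$, we get $y_j\in O$ for large $j$. But $\frC_{f'}$ avoids $O$. Hence $(y,0)\in\frC_f$.
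\end{proof}

\begin{proposition}\label{prop:interleave}
If $f'\ll f$, then $L_f:\cA_{f'}(U)\to\cA_f(U)$ is an equivalence.
\end{proposition}

\begin{proof}
First let $f'=f-c$ for a constant $c>0$. Let $T^s$ be the autoequivalence given by the Hamiltonian $1$, whose flow translates $t$. Then $T^c$ is an equivalence $\cA_{f-c}(U)\to\cA_f(U)$. We show that it agrees with $L_f$.

Let $F\in\cA_{f-c}(U)$ and $0<\delta<c$. Over $s<c-\delta$, the family $T^sF$ is supported in $\{u<-\delta\}$. So it is also a $g(u)$-family, for any $g\ge0$ equal to $1$ on $u\le-\delta$ and to $0$ on $u\ge0$. By Lemma \ref{lem:wrap}, $L_f$ inverts $F\to T^sF$ for all $0\le s<c$. By \eqref{eq:cont}, it also inverts $F\to T^cF$. The target is supported in $\{u=0\}$, so $L_fF=T^cF$.

In general, choose $c$ with $f-c\ll f'\ll f\ll f'+c$, and consider
$$\cA_{f-c}(U)\xrightarrow{L_{f'}}\cA_{f'}(U)\xrightarrow{L_f}\cA_f(U)\xrightarrow{L_{f'+c}}\cA_{f'+c}(U).$$
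These functors are reflections onto a decreasing chain of subcategories, so $L_fL_{f'}=L_f$ and $L_{f'+c}L_f=L_{f'+c}$. Both consecutive composites are therefore equivalences, by the first case. So the middle functor has a left and a right inverse.
\end{proof}

\subsection{Restriction to the core}

\begin{lemma}\label{lem:base}
If $U\subset B$ is nonempty, open and convex, then $\cA_f(B)\to\cA_f(U)$ is an equivalence.
\end{lemma}

\begin{proof}
There is a constant function $f'\ll f$. By Lemma \ref{lem:lands} and Proposition \ref{prop:interleave}, we may therefore assume $f$ is constant. Then $\frC_f\subset\{\beta=0\}$. Pick $b_0\in U$. The Hamiltonian $-\beta\cdot(b-b_0)$ vanishes on $\frC_f$, and its flow preserves $\frC_f$ and contracts $B$ linearly to $b_0$. Apply Lemma \ref{lem:shrink} with $\Omega=V_U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
By Theorem \ref{thm:anti}, it suffices to show that every open $\cN\supset K_I$ contains a neighborhood $\Omega$ of $K_I$ for which $\cT_{\frC_f}(V)\to\cT_{\frC_f}(\Omega)$ is an equivalence.

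Choose a bounded convex open $U\supset I$ with $K_{\overline U}\subset\cN$. Let $\psi$ be the flow of the Hamiltonian $-u$. It is generated by $-u\,\partial_u-Z_f$, and so preserves $\frC_f$. Put $W^+=W\cup([0,1]\times\partial W)$, and consider the compact set
$$Q=\{w\in W^+,\ b\in\overline U,\ |\beta|\le C,\ |u|\le1\}.$$
It is forward invariant under $\psi$, and every trajectory in $V_U$ enters its interior. A point of $\bigcap_r\psi^rQ$ has $u=0$, and its forward $Z_f$-trajectory stays in $Q$. That trajectory cannot leave $\{w\in W\}$, or it would go on to leave $Q$. Thus $\bigcap_r\psi^rQ\subset K_{\overline U}$. By compactness there is $r_0$ with $\psi^rQ\subset\cN$ for all $r\ge r_0$. Set
$$\Omega=\{v\in\operatorname{int}Q:\ \psi^rv\in\cN\text{ for }0\le r\le r_0\}.$$
This set is open and forward invariant, and it meets every trajectory in $V_U$. It lies in $\cN$. It contains $K_I$, because $K_I$ is forward invariant and lies in $\cN\cap\operatorname{int}Q$. Lemmas \ref{lem:base} and \ref{lem:shrink} now give equivalences
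$\cT_{\frC_f}(V)\to\cT_{\frC_f}(V_U)\to\cT_{\frC_f}(\Omega)$.
\end{proof}

\section{Maslov data and descent}\label{sec:descent}

To remove the assumption that $V$ lies in a cosphere bundle, we pass to the frame bundle. We phrase invariance as the statement that a restriction functor is an equivalence, since a statement of this form descends with no further coherences to check.

\subsection{Recollections}
We use two features of the construction of $\mush$ on a contact manifold $V$ with Maslov data \cite[\S\S9--10]{NS}.

\begin{enumerate}
\item[(M1)] Two choices of Maslov data differ by a map $V\to BPic(\cC)$, and the resulting sheaves of categories differ by the corresponding twist. On an open subset of a cosphere bundle, the fiber polarization gives the usual $\mush$ (see also \cite[Cor.~4.13]{CKNS}). So if $V\subset S^*M$ is open and $V\to M$ is a homotopy equivalence, then for any Maslov data, $\mush$ is the sheafification of $\cT$ for a suitable twist on $M$.

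\item[(M2)] Let $\varpi:E\to V$ be a fiber bundle. A neighborhood of the zero section $E$ in the relative cotangent bundle is a contact manifold, and it inherits Maslov data. The microsheaves on it which are supported along $E$ form the sheaf $\varpi^*\mush$, compatibly with supports.
\end{enumerate}

For vector bundles, (M2) expresses the independence of $\mush$ from the embedding and thickening used to define it. The general case follows by embedding $E$ fiberwise in $V\times\R^N$, since a tubular neighborhood of $E$ is then a thickening.

\subsection{A deformation of the Liouville form}
Let $f:W\to\R$ be as in Theorem \ref{thm:main}(2). On $[0,\infty)\times\partial W$, the Liouville field of $\lambda+df$ is outward transverse to the levels exactly when $Rf>-e^r$, where $R$ is the Reeb field of $\partial W$. This inequality survives multiplying $f$ by a function of $r$ with values in $[0,1]$. So $f$ extends to a compactly supported function on $\widehat W$ which satisfies the inequality and vanishes near $Cone(\Lambda)$.

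Choose $\kappa:\R\to[0,1]$ equal to $0$ for $b\le0$ and to $1$ for $b\ge1$. Then $\kappa(b)f(w)$ is admissible for $B=\R$. Write $\frC$ and $K_I$ for the associated sets. Their germs along $\{w\in W\}$ do not depend on the extension of $f$.

\begin{theorem}\label{thm:family}
For nonempty compact intervals $I'\subset I$, the restriction $\mush_\frC(K_I)\to\mush_\frC(K_{I'})$ is an equivalence.
\end{theorem}

\begin{proof}
Let $\dim W=2n$. Suppose first that $TW$ is trivial as a symplectic vector bundle. Put $M_0=\widehat W\times\R$, and choose $c>\sup|f|$. Lemma \ref{lem:embed} gives an open contact embedding of $\widehat W\times\R\times T^*\R^n$ in $S^*M_0$. Its projection to $M_0$ is a homotopy equivalence, and is the identity on $W\times[-c,c]\times0$. Taking the product with $T^*\R$ puts us in the setting of \S\ref{sec:model}, with $B=\R\times\R^n$ and $M=M_0\times\R$.

The set $K_{I\times0}$ projects injectively to $M$, because its points are determined by $(w,b)$. By (M2), it carries the same sheaf of categories as $K_I$. By (M1) and Theorem \ref{thm:model}, both categories in the statement are identified, through restriction, with the single category $\cT_{\frC_{\kappa f}}(V)$. This proves the theorem when $TW$ is trivial.

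In general, let $E\to W$ be the unitary frame bundle. Its fiber powers $E_j=E\times_W\cdots\times_WE$, with $j+1$ factors, are principal $U(n)^{j+1}$-bundles $\varpi_j:E_j\to W$. Let $W_j$ be the Liouville domain $W_{E_j}$ of Lemma \ref{lem:bundle}; its tangent bundle is trivial. Equip it with the closed set $\Lambda_j=\varpi_j^{-1}(\Lambda)\times0$ and the function $\varpi_j^*f$.

By that lemma, the trajectories in $E_j\times0$ cover those of $W$, and all other trajectories leave $W_j$ away from $\Lambda_j$. So the set $K_I$ for $W_j$ is $K_I\times_WE_j$. By (M2), the sheaf of categories on it is $\varpi_j^*\mush_\frC$. As $E\to W$ has local sections, descent gives
\begin{equation}\label{eq:descent}
\mush_\frC(K_I)=\lim_j\ \Gamma(K_I\times_WE_j,\ \varpi_j^*\mush_\frC),
\end{equation}
naturally in $I$. Restriction from $I$ to $I'$ is an equivalence on each term, hence on the limit.
\end{proof}

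\subsection{Proof of Theorem \ref{thm:main}}
By (M2), the categories attached to $I=\{-1\}$ and $I=\{2\}$ are $\Sh_\Lambda(W,\lambda)$ and $\Sh_\Lambda(W,\lambda+df)$. Theorem \ref{thm:family} with $I=[-1,2]$ gives (2).

We prove (1) together with the following assertion.
\begin{quote}
$(*)$ If $X$ is a compact $Z$-invariant subset of the core, then the objects of $\Sh_\Lambda(W,\lambda)$ supported in $X$ are closed under limits and colimits.
\end{quote}
When $TW$ is trivial, the proof above identifies $\Sh_\Lambda(W,\lambda)$ with the presentable category $\cT_{\frC_0}(V)$, now taking $B=\R^n$. Supports contained in $\{t=\beta=0\}$ are invariant under $Z$ and under translation in $B$, by involutivity. So the subcategory in $(*)$ is $\cT_{X\times B}(V)$, which is closed under limits and colimits.

In general, \eqref{eq:descent} writes $\Sh_\Lambda(W)$ as the limit of the $\Sh_{\Lambda_j}(W_j)$, and we may take this limit over face maps alone. Each face map $E_{j+1}\to E_j$ is a principal $U(n)$-bundle with a section. Pullback along it is therefore equivalent to the constant diagram functor $\mathcal D\to\Fun(U(n),\mathcal D)$, where $\mathcal D=\Sh_{\Lambda_j}(W_j)$ and $U(n)$ is regarded as a homotopy type. That functor preserves limits and colimits. Hence $\Sh_\Lambda(W)$ is presentable, and its limits and colimits are computed termwise. This gives (1) and $(*)$.

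For (3), write the Liouville form of $W'$ as $\lambda+df$, and extend $f$ to have compact support in the interior of $W$. Then $\Sh_\emptyset(W')$ is the subcategory of $\Sh_\Lambda(W,\lambda+df)$ of objects supported on the core of $W'$. Apply $(*)$ and (2).

For (4), a Weinstein neighborhood of $L$ is an exact embedding of a small disk bundle $D^*L$. Secondary Maslov data identifies $\Sh_\emptyset(D^*L)$ with $Loc(L)$ \cite[\S10]{NS}. Apply (3). \qed

\section{Failure of compact generation}\label{sec:notcg}

From now on $\cC=\Mod_{\FF_2}$. Then $Pic(\cC)=\Z$, Maslov data exists whenever $c_1=0$ \cite[\S1]{NS}, and a twist is a class in $H^1(-;\Z)$.

\subsection{Torus bundle domains}
Let $A\in SL_2(\Z)$ have eigenvalues $e^{\pm\ell}$ with $\ell>0$. Choose linear coordinates $x,y$ on $\R^2$ which diagonalize $A$. Let $G\cong\Z^2\rtimes\Z$ be the group of transformations of $\R^3$ generated by the lattice translations of the $(x,y)$-plane and by
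$$(x,y,z)\mapsto(e^\ell x,\ e^{-\ell}y,\ z-\ell).$$
The quotient $N=\R^3/G$ is the torus bundle over the circle with monodromy $A$. Put
$$W_A=N\times[-1,1]_\eta,\qquad\lambda=e^z\,dx+\eta\,e^{-z}\,dy.$$
The Liouville field is $\partial_z+2\eta\,\partial_\eta$, so the core is $N\times0$. The tangent bundle is trivial, since $\partial_z$ and $\partial_\eta$ frame a Lagrangian subbundle.

Write $W_{A,m}=W_A\times D^*T^m$, with corners rounded. We use the same symbol for any smaller Liouville domain containing its core, as this does not change $\Sh_\emptyset$.

Let $M=N\times T^m$, and let $(q,p)$ be coordinates on $T^*T^m$. Send a point $(x,y,z,\eta,q,p,t)$ of $V=\widehat W_{A,m}\times\R$ to the covector
$$e^z\,dx+\eta\,e^{-z}\,dy+t\,dz+p\,dq\qquad\text{at}\qquad(x+te^{-z},\ y,\ z,\ q).$$
This is $G$-equivariant, and it pulls the tautological form back to $dt+\lambda+p\,dq$. It identifies $V$ with the open subset of $S^*M$ where the coefficient of $dx$ is positive. The core $\frc$ becomes the section $[dx]$, which projects diffeomorphically to $M$. So (M1) and Theorem \ref{thm:model}, with $k=0$ and $f=0$, give
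\begin{equation}\label{eq:torus}
\Sh_\emptyset(W_{A,m})\simeq\cT_\frc(V).
\end{equation}
Here sheaves are twisted by a homomorphism $\nu:G\times\Z^m\to\Z$ determined by the Maslov data.

\subsection{Microsheaves from modules}
The group $G$ acts on the $x$-line by increasing affine maps. The eigenlines of $A$ are irrational, so this action is faithful and has dense orbits. All but countably many points have trivial stabilizer; fix such a point $x_0$. Consider the monoid and the algebra
$$P=\{g\in G:\ gx_0\ge x_0\},\qquad R=\FF_2[P\times\Z^m].$$
We grade $R$ by $\nu$, and regard it as a dg algebra with zero differential.

\begin{lemma}\label{lem:functor}
There is a functor $\Psi:\Mod_R\to\cT_\frc(V)$, preserving limits and colimits, with the following properties.
\begin{enumerate}
\item If every $g\in P\setminus\{1\}$ acts by zero on $H^*E$, then $\Psi E=0$.
\item If every $g\in P\setminus\{1\}$ acts injectively but not surjectively on $H^*E$, then $\Psi E\ne0$.
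\end{enumerate}
\end{lemma}

\begin{proof}
Regard the orbit $Y=Gx_0$ as an ordered set. Let $\Psi_0:\Fun(Y^{op},\cC)\to\sh(\R)$ be the colimit preserving linear functor which takes the presheaf represented by $e\in Y$ to the constant sheaf on $(-\infty,e)$, extended by zero. Then
\begin{equation}\label{eq:sections}
\Gamma([a,b],\Psi_0E)=\colim_{e\downarrow b}E(e),\qquad
\Gamma((a,b),\Psi_0E)=\lim_{e\uparrow b}E(e).
\end{equation}
Both sides of the first formula commute with colimits, and they agree naturally on representables. The second formula follows by taking the limit over compact subintervals. It shows that $\Psi_0$ preserves limits.

Pull back along the coordinate $x$ to the universal cover of $M$. This preserves limits and colimits, and the resulting sheaves are microsupported on the nonnegative multiples of $dx$. The construction is equivariant for $G\times\Z^m$, where we let $g$ act geometrically and also shift by $\nu(g)$.

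Now take invariants. On the target we get the $\nu$-twisted sheaves on $M$. On the source we get $\Mod_R$. Indeed, $G$ acts simply transitively on $Y$, so an invariant object amounts to a complex $E(x_0)$ on which each $g\in P\times\Z^m$ acts by
$$E(x_0)\simeq E(gx_0)[\nu(g)]\to E(x_0)[\nu(g)].$$
Composing with the projection to $\cT(V)$ defines $\Psi$.

For $e<e'$ in $Y$, the map $E(e')\to E(e)$ is, up to isomorphism and shift, the action of an element of $P\setminus\{1\}$. In case (1), all stalks of $\Psi_0E$ therefore vanish by \eqref{eq:sections}. In case (2), for $a<b$ the restriction from $[a,b]$ to $\{a\}$ is not surjective on cohomology. So the sheaf is not locally constant. Its microsupport then contains a positive multiple of $dx$, which lies in $V$.
\end{proof}

\subsection{A valuation ring}
The following ring is of the kind used by Dubrovin to construct nearly simple chain domains \cite{Dub}. We use it much as Keller used a commutative valuation ring to disprove the generalized smashing conjecture \cite{Kel}.

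\begin{lemma}\label{lem:ring}
There is a local domain $(\cO,\frm)$, not commutative, which contains $\FF_2[P]$ and has $P\setminus\{1\}\subset\frm$.
\end{lemma}

\begin{proof}
The group ring $\FF_2[G]$ is an iterated skew Laurent extension of $\FF_2$. So it is a Noetherian domain, and has a skew field of right fractions $D$. For nonzero $a\in\FF_2[G]$, define an increasing homeomorphism of $\R$ by
$$\rho_a(x)=\min\{gx:\ g\text{ occurs in }a\}.$$
We claim that $\rho_{ab}=\rho_a\circ\rho_b$. Suppose $x$ has trivial stabilizer. Then a unique $h$ occurring in $b$ minimizes $hx$, and a unique $g$ occurring in $a$ minimizes $ghx$. Every other pair gives a strictly larger value, so the term $gh$ does not cancel in $ab$. This proves the claim at such $x$, and by continuity everywhere.

Therefore $\rho$ extends to a homomorphism from $D^\times$ to the group of increasing homeomorphisms of $\R$. Put $\rho_0=+\infty$. The inequality $\rho_{a+a'}\ge\min(\rho_a,\rho_{a'})$ is clear on $\FF_2[G]$, and passes to $D$ by taking a common right denominator. So
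$$\cO=\{a\in D:\ \rho_a(x_0)\ge x_0\}$$
is a subring, and $\frm=\{a:\rho_a(x_0)>x_0\}$ is a two-sided ideal in it. If $a\in\cO\setminus\frm$, then $\rho_a$ fixes $x_0$, and so $a^{-1}\in\cO$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:notcg}]
Adjoin a central invertible variable $\mathsf u$ of degree one, and put
$$S=\cO[\mathsf u^{\pm1}],\qquad\overline S=(\cO/\frm)[\mathsf u^{\pm1}].$$
The formula $(g,v)\mapsto g\,\mathsf u^{\nu(g,v)}$ defines a map of graded algebras $R\to S$. By Lemmas \ref{lem:functor} and \ref{lem:ring}, we have $\Psi S\ne0$ and $\Psi\overline S=0$. In view of \eqref{eq:torus}, it suffices to show that $\Hom(F,\Psi S)=0$ for every compact object $F$ of $\cT_\frc(V)$.

Since $\Psi$ preserves limits and colimits, it has a left adjoint $\Psi^L$ which preserves compact objects. Thus $E=S\otimes_R\Psi^LF$ is a perfect $S$-module, and
$$\Hom_S(E,\overline S)=\Hom(F,\Psi\overline S)=0.$$
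As $\overline S$ is a graded skew field, this means $\overline S\otimes_SE=0$.

The module $E$ is a retract of a finite cell module, so $E\oplus E[1]$ is the cone of an endomorphism of one. It is therefore given by a free $\cO$-module of finite rank with an endomorphism $d$ of square zero, which is acyclic modulo $\frm$. Lift a contraction modulo $\frm$ to an endomorphism $h$. Then $dh+hd$ is congruent to the identity, so it is invertible because $\cO$ is local. It is also a null-homotopic chain map. Hence $E=0$, and $\Hom(F,\Psi S)=\Hom_S(E,S)=0$.
\end{proof}

\section{Liouville domains which are not Weinstein}\label{sec:examples}

\subsection{The obstruction}

\begin{proposition}\label{prop:obstruction}
Let $X$ be a Liouville domain with $c_1(X)=0$. Suppose some $W_{A,m}$ has an exact codimension zero embedding into the interior of a finite cover $\widetilde X$. Then $X$ has no exact embedding into a Weinstein manifold of the same dimension.
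\end{proposition}

\begin{proof}
Such an embedding would land in the interior of a Weinstein domain $W$. We first reduce to the case $c_1(W)=0$. Let $E\to W$ be the circle bundle of $\det TW$, with a connection which is trivial over $X$. By Lemma \ref{lem:bundle}, the domain $W_E$ has $c_1=0$ and is Liouville homotopic to a Weinstein domain. It contains $X\times D^*S^1$, a finite cover of which contains $W_{A,m+1}$. So we may assume that $c_1(W)=0$, and that $W$ is Weinstein up to Liouville homotopy. Choose Maslov data on $W$.

After a Liouville homotopy, the core of $W$ is subanalytic and isotropic \cite[Cor.~7.27]{GPS}. Microsheaves on such a core form a compactly generated category, generated by the objects which corepresent microstalks \cite[\S3]{Nad}, \cite[\S7]{GPS}, \cite[\S5]{LNS}. By Theorem \ref{thm:main}(2), $\Sh_\emptyset(W)$ is compactly generated.

Now consider the functors
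$$\Sh_\emptyset(W_{A,m})\to\Sh_\emptyset(\widetilde X)\to\Sh_\emptyset(X)\to\Sh_\emptyset(W).$$
The outer two come from Theorem \ref{thm:main}(3). The middle one is pushforward along the cover. Locally on $X$ it is a finite direct sum, so it is conservative and is both left and right adjoint to pullback. Thus the composite is conservative and preserves limits and colimits. Its left adjoint then takes a set of compact generators to a set of compact generators. This contradicts Theorem \ref{thm:notcg}.
\end{proof}

It remains to place $W_{A,m}$ in a finite cover of a domain with little homology. We use a mapping torus whose monodromy has no invariants or coinvariants on homology, a device which also underlies McLean's exotic Stein structures \cite{McL}.

Let $\zeta=e^{\pi i/3}$, and let $\Sigma$ be the torus $\CC/\Z[\zeta]$ with a small round disk about $0$ removed. Multiplication by $\zeta$ generates an action of $\Z/6$ on $\Sigma$. By averaging, we choose an invariant Liouville form. We need two facts.

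\begin{itemize}
\item On $H_1(\Sigma)=\Z[\zeta]$, the operator $\zeta-1=\zeta^2$ is invertible.
\item The surface $\Sigma$ contains an exactly embedded $D^*S^1$. Indeed, the image of the line $\R+\zeta/2$ is a circle which $\zeta^3=-1$ preserves, reversing its orientation. So the Liouville form integrates to zero along it.
\end{itemize}

\subsection{Dimension six}
The domain $W_{A^6}$ is a cyclic six-fold cover of $W_A$. Put
$$X=(W_{A^6}\times\Sigma)/(\Z/6),$$
for the diagonal action, with corners rounded. Its six-fold cover contains $W_{A^6,1}$. Its tangent bundle is the sum of the pullback of $TW_A$ and a flat line bundle pulled back from the base circle of $N$. So $c_1(X)=0$, and Proposition \ref{prop:obstruction} applies to $X$.

Up to homotopy, $X$ is the mapping torus of $A\times\zeta^{\pm1}$ on $T^2\times\Sigma$. On the top homology
$$H_3(T^2\times\Sigma)=H_2(T^2)\otimes H_1(\Sigma),$$
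the monodromy minus the identity is invertible. By the Wang sequence, $H_j(X)=0$ for $j\ge4$, and $H_3(X)$ injects into the free group $H_2(T^2\times\Sigma)$.

The domain $X$ fibers over $N$ with fiber $[-1,1]\times\Sigma$. So $\partial X$ is connected and $\pi_1(\partial X)\to\pi_1(X)$ is onto. Attach Weinstein $2$-handles along isotropic circles generating $\pi_1(\partial X)$. The result is a Liouville domain $X'\supset X$ such that $X'$ and $\partial X'$ are simply connected, and $H_j(X')=H_j(X)$ for $j\ge3$.

By Smale's theorem \cite{Sm}, a simply connected compact manifold of dimension at least six with simply connected boundary has a handle decomposition with the least number of handles of each index that its homology allows. So $X'$ needs no handles of index above three. Any symplectic embedding of $X'$ into a Weinstein manifold is exact, as $X'$ is simply connected. It would restrict to an exact embedding of $X$, which is impossible. This proves Theorem \ref{thm:nonweinstein} for $n=3$.

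\subsection{Balls}
Let $n\ge4$. Put $Y=(\Sigma\times D^*S^1)/(\Z/6)$, where $\Z/6$ acts on $S^1$ by rotation. The mapping torus of $\zeta$ on $\Sigma$ is the complement of a trefoil knot, and $Y$ is its product with an interval. Attach a Weinstein $2$-handle along a Legendrian knot in $\partial Y$ homotopic to a meridian. The resulting Liouville domain $Y'$ is simply connected and acyclic, hence contractible. Put
$$X=W_A\times Y'\times D^*T^{n-4}.$$
It contains the domain $X_0=W_A\times Y\times D^*T^{n-4}$, whose six-fold cover $W_A\times\Sigma\times D^*T^{n-3}$ contains $W_{A,n-2}$. The bundle $TX$ has a unitary trivialization, so Proposition \ref{prop:obstruction} applies to $X_0$. It therefore suffices to enlarge $X$ to a Liouville domain diffeomorphic to the ball.

The manifold $X$ is homotopy equivalent to $N\times T^{n-4}$, which has dimension $n-1$. So it can be made contractible by attaching finitely many cells of dimensions between $2$ and $n$. We realize these cells one at a time by smooth handles, extending the stable framing given by our trivialization of $TX$.

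Let $X'$ be the manifold at some stage. It has the homotopy type of a complex of dimension at most $n$. It is built from handles of index at most $n+1$, because this holds for the product $X$. Since $n+1\le2n-3$, we have $\pi_1(\partial X')=\pi_1(X')$. Lefschetz duality with local coefficients and the relative Hurewicz theorem then show that $(X',\partial X')$ is $(n-1)$-connected.

Thus the next attaching map $S^{j-1}\to X'$, with $j\le n$, can be deformed into $\partial X'$. By general position it can be made an embedding. The stable framing of $X'$ determines a stable normal framing of this sphere for which the framing extends over the handle. This normal framing destabilizes, since the normal bundle has rank $2n-j>j-1$. So the handle can be attached.

We end with a compact contractible manifold $X''$ with simply connected boundary. By the $h$-cobordism theorem it is a ball. Our frame of $TX$ extends stably over $X''$. It then extends unstably, because $X$ has homotopy dimension $n-1$. In particular, the symplectic form of $X$ extends to a nondegenerate two-form on $X''$.

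Finally we apply Eliashberg's existence theorem \cite[Thm.~13.1]{CE}. It states that a cobordism of dimension $2n>4$, with a Morse function of index at most $n$ and a nondegenerate two-form extending a Liouville structure near the negative boundary, has a Weinstein structure extending that Liouville structure. Applied to $X''\setminus\operatorname{int}X$, it makes $X''$ a Liouville domain containing $X$. As before, every symplectic embedding of $X''$ is exact. This completes the proof of Theorem \ref{thm:nonweinstein}. \qed

\begin{remark}
Taking the boundary connected sum with this ball changes neither the diffeomorphism type of a domain nor its homotopy class of nondegenerate two-forms. So every Weinstein domain of dimension at least eight carries, in the same class, a Liouville structure which is not Weinstein up to homotopy.
\end{remark}

\appendix

\section{Two ways to thicken a Liouville domain}

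We record the elementary geometry used above. The first construction is the relative cotangent bundle of \cite[App.~A]{NS}, in the case of a principal bundle.

\begin{lemma}\label{lem:bundle}
Let $\varpi:E\to W$ be a principal bundle with compact structure group $H$ and connection $\theta$. Fix an invariant norm on $\mathfrak h^*$, and put
$$W_E=E\times\{\mu\in\mathfrak h^*:|\mu|\le\epsilon\},\qquad\lambda_E=\varpi^*\lambda+\langle\mu,\theta\rangle.$$
For small $\epsilon$, after rounding corners, this is a Liouville domain with $TW_E\cong\varpi^*TW\oplus\mathfrak h_\CC$. Its Liouville field $Z_E$ satisfies $Z_E\mu=\mu$, and along $E\times0$ it covers $Z$. One $\epsilon$ serves for any compact family of $\lambda$ and $\theta$. If $W$ is Weinstein and $H=U(1)$, then $W_E$ is Liouville homotopic to a Weinstein domain.
\end{lemma}

\begin{proof}
Along $\mu=0$ we have $d\lambda_E=\varpi^*d\lambda+\langle d\mu\wedge\theta\rangle$. This gives nondegeneracy for small $\epsilon$, and the description of the tangent bundle.

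The form $\lambda_E$ is $H$-invariant, and its value on the vector field generated by $\xi\in\mathfrak h$ is $\langle\mu,\xi\rangle$. Cartan's formula then gives $Z_E\mu=\mu$. So $Z_E$ is tangent to $E\times0$, and pairing with horizontal vectors shows that it covers $Z$ there. Hence it points outward along both faces of the boundary when $\epsilon$ is small.

For the last assertion, let $\varphi$ be a Morse function for which $Z$ is gradient-like. Deform $\theta$ to be trivial near the critical points of $\varphi$. There $\lambda_E$ is the product form with $T^*S^1$. Elsewhere $Z_E$ increases $\varpi^*\varphi$, if $\epsilon$ is small. So $Z_E$ is gradient-like for the Morse--Bott function $\varpi^*\varphi+\mu^2$. The usual perturbation of the Liouville form on $T^*S^1$, made near each critical circle, gives a Weinstein structure.
\end{proof}

\begin{lemma}\label{lem:embed}
Suppose $\dim W=2n$ and $TW$ is trivial. Let $M_0=\widehat W\times\R$, with contact form $\alpha=dt+\lambda$, and let $c>0$. There is an open contact embedding $M_0\times T^*\R^n\to S^*M_0$ which sends $(v,0)$ to $[\alpha_v]$ for all $v\in W\times[-c,c]$.
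\end{lemma}

\begin{proof}
The section $v\mapsto[\alpha_v]$ is a contact embedding of $M_0$ in $S^*M_0$. Along it, the tangent spaces of the cosphere fibers form a Lagrangian subbundle of the contact distribution which is transverse to $\xi=\ker\alpha$. This subbundle is the graph of an anti-symplectic isomorphism from $\xi$ to the symplectic normal bundle. So the normal bundle is trivial. By the contact neighborhood theorem \cite[\S2.5]{Ge2}, the section extends to a contact embedding $j$ of a neighborhood of $W\times[-c,c]\times0$ in $M_0\times T^*\R^n$.

Consider the complete contact vector field
$$\Theta=t\,\partial_t+Z+\tfrac12(q\,\partial_q+p\,\partial_p)$$
on $M_0\times T^*\R^n$. Let $\cN$ be the product of small enlargements of $W$ and $[-c,c]$ with a small ball, chosen open and relatively compact in the domain of $j$. The backward flow of $\Theta$ preserves $\cN$ and carries every point into it. Choose a compactly supported contact vector field $\Theta'$ on $S^*M_0$ which equals $j_*\Theta$ on $j(\cN)$. Then
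$$v\mapsto\phi^r_{\Theta'}\big(j(\phi^{-r}_\Theta v)\big)$$
is independent of $r$ once $\phi_\Theta^{-r}v\in\cN$. It defines an injective local contactomorphism on all of $M_0\times T^*\R^n$, which agrees with $j$ on $\cN$.
\end{proof}

\end{document}
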